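\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbf{R}}
\renewcommand{\S}{\mathbf{S}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\poly}{\mathsf{P}}
\newcommand{\ol}{\overline}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Minkowski's inequality in high dimensions]
{Total mean curvature and Minkowski's inequality\\
in Cartan-Hadamard manifolds of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every Cartan-Hadamard manifold of sufficiently high dimension, the total mean curvature of a convex hypersurface is at least that of the Euclidean sphere with the same area. Among smooth hypersurfaces, equality characterizes boundaries of flat balls. The dimension threshold is an absolute constant. The proof contracts the hypersurface by a barycenter map, whose weights come from a random partition of unity. This gives the inequality up to an error smaller than every power of the dimension, which is then removed by a spectral argument.
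\end{abstract}

\maketitle

\section{Introduction}
Let $M^n$ be a Cartan-Hadamard manifold, that is, a Riemannian manifold which is complete, simply connected, and nonpositively curved. A \emph{convex hypersurface} $\Gamma\subset M$ bounds a compact convex set $\Omega$ with nonempty interior. When $\Gamma$ is smooth, its \emph{total mean curvature} is
$$
\M(\Gamma):=\int_\Gamma H,
$$
where $H$ is the sum of the principal curvatures. Minkowski \cite{minkowski} proved that in $\R^3$ spheres minimize $\M$ among convex surfaces of given area $|\Gamma|$. The same holds in $\R^n$ by the Alexandrov-Fenchel inequalities \cite{schneider}. We show that in high dimensions this bound survives in nonpositive curvature:

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ such that, for $n\geq n_0$, every smooth convex hypersurface $\Gamma\subset M^n$ satisfies
\begin{equation}\label{eq:main}
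\M(\Gamma)\geq (n-1)\,|\S^{n-1}|^{\frac1{n-1}}\,|\Gamma|^{\frac{n-2}{n-1}},
\end{equation}
with equality only if $\Omega$ is isometric to a Euclidean ball.
\end{theorem}

No pinching, symmetry, or lower curvature bound is assumed. Ghomi and Spruck \cite{gs-minkowski} proved \eqref{eq:main} for $n=3$, and Hong \cite{hong} refined their result. Those proofs use harmonic mean curvature flow, together with the lower bound $|\S^{n-1}|$ for the total Gauss-Kronecker curvature. For $n=3$, the equality case of that bound was settled for all closed surfaces by Ghomi, Hoisington, Raffaelli, and Stavroulakis \cite{ghrs}. Ghomi and Stavroulakis \cite{gst} have since obtained the bound for $n=4$, and for symmetric, locally conformally flat, or sufficiently pinched manifolds. Meanwhile the isoperimetric inequality, which precedes \eqref{eq:main} in the Alexandrov-Fenchel sequence, was established for $n\leq 9$ by Chen, Ghomi, and Wang \cite{cgw}, and in all dimensions by OpenAI \cite{openai}. The latter work proves a sharp Sobolev inequality on hypersurfaces, which bounds $\int_\Gamma H^2$ from below. For convex $\Gamma$, inequality \eqref{eq:main} strengthens that bound by replacing the $L^2$ norm of $H$ with its $L^1$ norm. To our knowledge, the literature contains no proof of \eqref{eq:main} for general $M$ in any dimension $n\geq5$.

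The proof uses neither curvature flows nor a bound on total Gauss-Kronecker curvature. We first show that any map $q\colon\Gamma\to M$ which contracts $\Gamma$ without moving it far gives a lower bound for $\M(\Gamma)$ (Proposition~\ref{prop:div}). Convexity contributes a surplus to this bound which grows with $n$. Next we construct a partition of unity on $\Gamma$ which detects its area (Proposition~\ref{prop:partition}). This construction iterates the balancing argument of \cite{openai}, which descends from Hersch \cite{hersch} and Li-Yau \cite{li-yau}, in the manner of Eldan's stochastic localization \cite{eldan}. We let $q$ be the associated barycenter map, in the spirit of Karcher \cite{karcher} and Besson-Courtois-Gallot \cite{bcg}. The surplus pays for the errors of many scales, and yields \eqref{eq:main} up to a factor $1-Ce^{-n^c}$ (Proposition~\ref{prop:almost}). Hence a counterexample would have to be extremely close, in measure, to a Euclidean sphere. We finish by expanding its radial function in spherical harmonics (Proposition~\ref{prop:spectral}), as Fuglede \cite{fuglede} and Glaudo \cite{glaudo} did for $C^1$ perturbations of spheres in $\R^n$.

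One expects \eqref{eq:main} to hold for all $n$, and Theorem~\ref{thm:main} falls short of that by finitely many dimensions. The constant $n_0$ could be computed from the proof, but it is very large and we do not estimate it.

\section{A Divergence Inequality}\label{sec:div}
Throughout, $m:=n-1$ is assumed to be sufficiently large. The letters $C$, $c$ denote positive absolute constants. The symbols $\poly$ and $\epsilon$ denote positive numbers, depending only on $m$, with
$$
\poly\leq Cm^C,\qquad \epsilon\leq Ce^{-m^c}.
$$
All four may change from one occurrence to the next. Quantities bounded by $\epsilon$ are called \emph{negligible}. Note that $\poly\epsilon^c$ is negligible.

Let $\Gamma$ be a smooth convex hypersurface with outward normal $\nu$ and shape operator $A$, so that $0\leq A\leq HI$. Unless indicated otherwise, integrals from now on are over $\Gamma$, with respect to
$$
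\sigma:=\text{area}/|\S^m|.
$$
We write $\nabla$, $\Div$ for derivatives on $\Gamma$, $\ol\nabla$ for those on $M$, and $(\cdot)^\top$ for the tangential part. For a linear map $L$, $|L|$ is the Hilbert-Schmidt norm and $\|L\|_1$ is the sum of the singular values. For $p\in M$ set $\log_p:=\exp_p^{-1}$ and
$$
\rho_p:=\tfrac12\dist(p,\cdot)^2,\qquad X_p:=\ol\nabla\rho_p,\qquad E_p:=\ol\nabla^2\rho_p-I,\qquad e_p:=\tr_{T\Gamma}E_p.
$$
So $X_p(x)=-\log_xp$ and $E_pX_p=0$. Nonpositive curvature enters through two standard facts: $\log_p$ is $1$-Lipschitz, and $E_p\geq0$. For $v\in T\Gamma$,
\begin{equation}\label{eq:first}
\nabla_vX_p^\top=v+(E_pv)^\top-\langle X_p,\nu\rangle Av,\qquad
\Div X_p^\top=m+e_p-H\langle X_p,\nu\rangle.
\end{equation}
We need a version of the last identity in which $p$ moves, and the coefficient of $H$ is one.

\begin{proposition}\label{prop:div}
Let $q\colon\Gamma\to M$ be smooth, and $W>0$, $G_0\geq0$ be constants. Set $P(x):=WX_{q(x)}(x)$, $e_q(x):=e_{q(x)}(x)$, and
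$$
G:=\max\Big\{G_0,\ \sqrt{|P|^2-\tfrac13|P^\top|^2}\Big\},\qquad Z:=P^\top/G,
$$
assuming that $G>0$. Then $|Z|^2\leq3/2$, and almost everywhere
\begin{align}
H+\Div Z&\geq\frac WG\Big(m+e_q-\|dq\|_1-\tfrac23|Z|^2\Big),\label{eq:div}\\
|\nabla G|&\leq W\big(1+e_q+\|dq\|_1\big)+GH.\label{eq:gradG}
\end{align}
\end{proposition}

\begin{proof}
The bound on $|Z|$ is immediate. The derivative of $P$ along $\Gamma$ is
$$
L:=\ol\nabla P=W(I+E_q-B),\qquad B:=d(\log_x)_q\circ dq,
$$
and $\|B\|_1\leq\|dq\|_1$. Put $z:=|Z|$ and $s:=\langle P,\nu\rangle/G$. Then $|s|\leq1$ and $\nabla_vP^\top=(Lv)^\top-GsAv$. Almost everywhere on $\{G=G_0\}$ we have $\nabla G=0$, so $\Div Z=\tr_{T\Gamma}L/G-sH$, and both claims follow.

Suppose now that $G>G_0$. Then $s^2=1-\frac23z^2$. Set $\xi:=P/G-Z/3=\frac23Z+s\nu$, so that $|\xi|\leq1$. Differentiating $G^2$ gives
$$
\nabla_vG=\langle\xi,Lv\rangle+\tfrac13Gs\langle AZ,v\rangle.
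$$
Since $E_qP=0$, we have $E_q\xi=-E_qZ/3$, and \eqref{eq:gradG} follows. Furthermore,
\begin{equation}\label{eq:divZ}
\Div Z=\frac{\langle L,Q\rangle}G-s\Big(H+\tfrac13\langle AZ,Z\rangle\Big),\qquad Qv:=v-\langle Z,v\rangle\xi,
\end{equation}
where $L$ and $Q$ are viewed as maps $T_x\Gamma\to T_xM$. By the arithmetic-geometric mean inequality,
$$
s^2\big(1+\tfrac13z^2\big)^2=\big(1-\tfrac23z^2\big)\big(1+\tfrac13z^2\big)^2\leq1.
$$
So, by convexity, the term subtracted in \eqref{eq:divZ} is at most $H$. Next, $Q$ fixes the tangent vectors orthogonal to $Z$. It maps $Z/z$ to $s^2Z/z-sz\nu$, which is orthogonal to those vectors and has squared length $s^2(1+z^2/3)\leq1$. Thus $Q$ has operator norm at most one, and $\langle B,Q\rangle\leq\|dq\|_1$. Finally, $\langle I,Q\rangle=m-\frac23z^2$ and $\langle E_q,Q\rangle=e_q+\frac13\langle E_qZ,Z\rangle\geq e_q$. This proves \eqref{eq:div}.
\end{proof}

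For a fixed center we obtain:

\begin{lemma}\label{lem:fixed}
Let $p$ be an interior point of $\Omega$, $r:=\dist(p,\cdot)$, and $\theta\in[0,\pi/2)$ be the angle between $X_p$ and $\nu$. There is a smooth tangent vector field $Z$ with $|Z|\leq2\sin\theta$ and
$$
H+\Div Z\geq\frac1r\Big(m+e_p+\frac m{40}\sin^2\theta\Big)+\frac38H\sin^2\theta.
$$
\end{lemma}

\begin{proof}
Let $Z_1$ be given by Proposition~\ref{prop:div} with $q\equiv p$, $W=1$, $G_0=0$, and put $z:=|Z_1|$. Then $\sin\theta\leq z\leq2\sin\theta$, and $r/G=\sqrt{1+z^2/3}\geq1+z^2/7$. So $H+\Div Z_1\geq(m+e_p+\frac m8\sin^2\theta)/r$. For $Z_2:=\nabla r$, \eqref{eq:first} gives
$$
H+\Div Z_2=(m+e_p-\sin^2\theta)/r+H(1-\cos\theta).
$$
Since $1-\cos\theta\geq\frac12\sin^2\theta$, we may take $Z:=(Z_1+3Z_2)/4$.
\end{proof}

\section{Partitions of Unity}\label{sec:partition}
Set
$$
a:=\frac m{m-2},\qquad c_m:=\frac4{m(m-2)},\qquad \|u\|^2:=\Big(\int |u|^{2a}\Big)^{1/a}.
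$$
The sharp constant in \eqref{eq:main} will come from Aubin's inequality \cite{aubin}, which holds on every closed Riemannian $m$-manifold. In our normalization it states that for each $\zeta>0$ there is a constant $B$ such that
\begin{equation}\label{eq:aubin}
\|u\|^2\leq(1+\zeta)\,c_m\int|\nabla u|^2+B\int u^2
\end{equation}
for all Lipschitz functions $u$. We will need no information about $B$. For $u>0$ put
$$
\lambda_u:=\big(u/\|u\|\big)^{2/(m-2)}.
$$

A \emph{bubble} is a pair $(p,y)\in M\times(0,\infty)$, whose entries we call its center and width. With $r:=\dist(p,\cdot)$, we associate to it
$$
\omega:=\frac2{r^2+y^2},\qquad\beta:=y\omega,\qquad V:=\omega X_p=-\ol\nabla\log\omega.
$$
Note that
\begin{equation}\label{eq:bubble}
|V|^2+\beta^2=2\omega,\qquad|V|\leq1/y.
\end{equation}
A \emph{partition} of a function $w>0$ on $\Gamma$ is a finite family of smooth functions $u_i>0$ with $\sum u_i^2=w$, together with a bubble $(p_i,y_i)$ for each $i$. We say that it is \emph{coarse} if $\sum u_i^2/y_i^2\leq w\sqrt m/18$. Its \emph{excess} is the function
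$$
\D:=\frac1w\Big(\sum_i\big(\beta_i^2u_i^2-c_m|\nabla u_i|^2\big)+c_m|\nabla\sqrt w|^2\Big).
$$
The aim of this section is to prove:

\begin{proposition}\label{prop:partition}
Let $u>0$ be smooth with $\lambda_u\leq2$. Then $u^2$ has a coarse partition such that $\D\geq0$, and
$$
\int gu^2\D\geq\int gu^2\lambda_u^2-\epsilon\int\Big(\big(1+H+|\nabla g|\big)u^2+|\nabla u|^2\Big)
$$
for every Lipschitz function $g$ with $\frac14m^{-1/4}\leq g\leq1$.
\end{proposition}

We will split $u^2$ at random, again and again, into more concentrated pieces (Section~\ref{subsec:split}). The early generations form the partition, while the contribution of the later ones is bounded by a negligible multiple of $H$ (Section~\ref{subsec:process}). The sum over all generations telescopes, and is estimated by \eqref{eq:aubin} (Section~\ref{subsec:limit}).

\subsection{Splitting along a bubble}\label{subsec:split}
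The two lemmas here adapt computations from \cite[Secs.~2--3]{openai}. The point of the first is that it is linear in $H$.

\begin{lemma}\label{lem:tail}
For any bubble, smooth function $u$, and Lipschitz function $g\geq0$,
$$
\int g\big(\beta^2u^2-c_m|\nabla u|^2\big)\leq\frac2{my}\int\big(gH+|\nabla g|\big)u^2.
$$
\end{lemma}

\begin{proof}
By \eqref{eq:first} and \eqref{eq:bubble},
$$
\Div V^\top\geq m\omega-|V|^2-H/y=\tfrac m2\beta^2+\tfrac{m-2}2|V|^2-H/y.
$$
Completing a square gives $\Div(u^2V^\top)\geq\frac m2(\beta^2u^2-c_m|\nabla u|^2)-Hu^2/y$. Now multiply by $g$ and integrate by parts.
\end{proof}

Composing $\log_p/y$ with inverse stereographic projection yields the map
$$
\Phi:=(\beta\log_p,\ \beta y-1)\colon\Gamma\to T_pM\oplus\R,\qquad|\Phi|=1,\qquad|d\Phi|^2\leq m\beta^2.
$$
Given a smooth $u>0$, let $\mu$ be the probability measure proportional to $u^{2a}\sigma$. A bubble is \emph{balanced} for $u$ if $\int\Phi\,d\mu=0$. Balanced bubbles exist, because they are the critical points of
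$$
(p,y)\mapsto\int\log\frac{r^2+y^2}y\,d\mu,
$$
and this function tends to $+\infty$ as $(p,y)$ leaves compact sets. Indeed the integrand is at least $\max\{\log y,\ \log2r,\ 2\log r-\log y\}$, and $\int\log r\,d\mu$ is bounded below uniformly in $p$. For a balanced bubble $\int y^2/(r^2+y^2)\,d\mu=1/2$, and therefore
\begin{equation}\label{eq:half}
\mu(r\leq2y)\geq3/8.
\end{equation}

\begin{lemma}\label{lem:split}
Let $(p,y)$ be balanced for $u$, and $0<h\leq1/m$. There is a random smooth function $u'>0$, with finitely many possible values, such that $\E u'^2=u^2$,
$$
0\leq c_m\E|\nabla u'|^2-c_m|\nabla u|^2\leq\frac{h^2}{m-2}\beta^2u^2,
$$
and, for $1\leq b\leq2$,
$$
\E u'^{2b}=u^{2b}\,e^{\frac{b(b-1)}2h^2+O(h^3)},\qquad
\int u'^{2a}=e^{\frac{a(a-1)}2h^2+O(h^3)}\int u^{2a}.
$$
The last identity holds for every value of $u'$, and the implied constants depend only on $m$.
\end{lemma}

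\begin{proof}
Let $\Phi_j$ be the components of $\Phi$ in an orthonormal basis which diagonalizes $\int\Phi\otimes\Phi\,d\mu$. With independent fair signs $\xi_j=\pm1$, set
$$
\phi:=h\sum\xi_j\Phi_j,\qquad u':=u\sqrt{1+\sin\phi}=u\big(\cos\tfrac\phi2+\sin\tfrac\phi2\big).
$$
Since $\phi$ and $-\phi$ have the same distribution, $\E u'^2=u^2$ and $\E|\nabla u'|^2=|\nabla u|^2+\frac14h^2u^2|d\Phi|^2$. Furthermore $\E\phi=0$ and $\E\phi^2=h^2$ at each point, while $\int\phi\,d\mu=0$ and $\int\phi^2d\mu=h^2$ for each choice of signs. The last two identities follow by Taylor expansion.
\end{proof}

\subsection{Construction of the partition}\label{subsec:process}
By homogeneity, we may assume in Proposition~\ref{prop:partition} that $\|u\|=1$. Then $u^2\lambda_u^2=u^{2a}=\lambda_u^m\leq2^m$, and $1\leq4\int u^2$. Set
$$
\delta:=m^{-1/2},\qquad T:=m^{1/8},\qquad\ell(\tau):=m^{-1/6}e^{-(1/2+\delta)\tau}.
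$$
Choose $h_k>0$ with $\sum h_k^2=\infty$, and with $\sum h_k^3$ so small that all $h_k$, and the sum of all the terms $O(h_k^3)$ below, are negligible. Let $\tau_0:=0$ and
$$
\tau_{k+1}:=\tau_k+\log\Big(1+\frac{h_k^2}{m-2}\Big),\qquad
t_k:=e^{-\tau_k}-e^{-\tau_{k+1}}=e^{-\tau_{k+1}}\frac{h_k^2}{m-2}.
$$

Define a random sequence $(u_k,p_k,y_k)$ as follows, starting from $u_0:=u$. Given $u_k$, choose a balanced bubble $(p_k,y)$ for it. If $y\geq\ell(\tau_k)$, set $y_k:=y$, and obtain $u_{k+1}$ from Lemma~\ref{lem:split} with $h=h_k$. Otherwise we \emph{stop}: set $N:=k$, $y_k:=\ell(\tau_k)$, and let the sequence be constant from then on. Put $N:=\infty$ if we never stop. Each term of the sequence has finitely many possible values, $\E u_k^2=u^2$, and $y_k\geq\ell(\tau_k)$.

Set $I_k:=c_m\E|\nabla u_k|^2$ and $J_k:=\E(\beta_k^2u_k^2)-I_k$. By Lemma~\ref{lem:split}, $I_k$ is nondecreasing and
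$$
e^{-\tau_{k+1}}I_{k+1}-e^{-\tau_k}I_k\leq t_k\big(\E(1_{k<N}\,\beta_k^2u_k^2)-I_k\big).
$$
Summation gives the pointwise inequality
\begin{equation}\label{eq:telescope}
\sum_{k<j}t_kJ_k+I_0\geq e^{-\tau_j}I_j+\E\Big(1_{N<j}\big(e^{-\tau_N}-e^{-\tau_j}\big)\beta_N^2u_N^2\Big).
\end{equation}

Let $j_0$ be the first index with $\tau_{j_0}\geq T$. Then $s:=e^{-\tau_{j_0}}$ is negligible. Our partition consists of all possible values of $(u_k,p_k,y_k)$ for $k<j_0$, where $u_k^2$ is multiplied by the probability of that value and by $t_k/(1-s)$. It is coarse, since
$$
\frac1{1-s}\sum_{k<j_0}t_k\,\ell(\tau_k)^{-2}\leq Cm^{1/3}T\leq\frac{\sqrt m}{18}.
$$
Its excess satisfies
$$
(1-s)u^2\D=\sum_{k<j_0}t_kJ_k+(1-s)I_0\geq s(I_{j_0}-I_0)\geq0.
$$
In particular $u^2\D\geq\sum_{k<j_0}t_kJ_k+I_0-\epsilon|\nabla u|^2$. Since $\sum_{k\geq j_0}t_k/\ell(\tau_k)$ is negligible, Lemma~\ref{lem:tail} gives
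$$
\sum_{j_0\leq k<j}t_k\int gJ_k\leq\epsilon\int\big(H+|\nabla g|\big)u^2
$$
for all $j$. So Proposition~\ref{prop:partition} follows once we show that
\begin{equation}\label{eq:liminf}
\liminf_{j\to\infty}\int g\Big(\sum_{k<j}t_kJ_k+I_0\Big)\geq\int gu^{2a}-\epsilon.
\end{equation}

\subsection{Passing to the limit}\label{subsec:limit}
To prove \eqref{eq:liminf}, set $f_k:=(e^{-\tau_k}u_k^2)^a$ for $k\leq N$. Note that $\tau_{k+1}-\tau_k=\frac{a-1}2h_k^2+O(h_k^3)$. Thus Lemma~\ref{lem:split} yields
\begin{equation}\label{eq:mart}
\Big|\int f_k-1\Big|\leq\epsilon,\qquad\E f_{\min\{j,N\}}\geq(1-\epsilon)u^{2a}.
\end{equation}
We estimate the two terms on the right of \eqref{eq:telescope} separately.

For the first term, apply \eqref{eq:aubin} to $\sqrt g\,u_j$. The terms which contain $\nabla g$ may be absorbed by increasing $\zeta$ slightly and enlarging $B$. On the event $\{N\geq j\}$, H\"older's inequality gives
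$$
e^{-\tau_j}\|\sqrt g\,u_j\|^2=\Big(\int g^af_j\Big)^{1/a}\geq\int gf_j-\epsilon.
$$
Since $e^{-\tau_j}\E\int u_j^2\to0$, it follows that for all large $j$
\begin{equation}\label{eq:unstopped}
e^{-\tau_j}\int gI_j\geq\E\Big(1_{N\geq j}\int gf_j\Big)-\epsilon.
\end{equation}

For the second term, apply Lemma~\ref{lem:split} with $b=a(1+\delta)$. At step $k<N$, the conditional expectation of $f_k^{1+\delta}$ is multiplied by the exponential of
$$
\frac{b(b-a)}2h_k^2+O(h_k^3)\leq\frac{m\delta}2(1+2\delta)(\tau_{k+1}-\tau_k)+O(h_k^3).
$$
So the quantities
$$
R_k:=\int\big(e^{-(1+2\delta)\tau_k}f_k^{2/m}\big)^{m\delta/2}f_k
$$
satisfy $\E R_{\min\{j,N\}}\leq2R_0\leq2\cdot2^{m\delta}$. As $m\delta=\sqrt m$, the event that $N<\infty$ and $R_N>4^{m\delta}$ has negligible probability.

Suppose that $N<\infty$ and $R_N\leq4^{m\delta}$. Let $\mu$ be the probability measure proportional to $f_N\sigma$. By Markov's inequality, $f_N^{2/m}\leq25e^{(1+2\delta)\tau_N}$ outside a set of $\mu$-measure at most $1/8$. The balanced bubble at which we stopped has width less than $y_N$. So, by \eqref{eq:half}, $\beta_N\geq2/(5y_N)$ on a set of $\mu$-measure at least $3/8$. Thus $\beta_N^2f_N^{-2/m}\geq cm^{1/3}$ on a set of $\mu$-measure at least $1/4$. By the lower bound on $g$,
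$$
e^{-\tau_N}\int g\beta_N^2u_N^2=\int g\beta_N^2f_N^{1-2/m}\geq cm^{1/12}\geq\int gf_N.
$$
By Fatou's lemma, the integral of $g$ times the last term in \eqref{eq:telescope} therefore has lower limit at least $\E(1_{N<\infty}\int gf_N)-\epsilon$. Adding \eqref{eq:unstopped} and using \eqref{eq:mart}, we obtain \eqref{eq:liminf}. This completes the proof of Proposition~\ref{prop:partition}.

\section{An Almost Sharp Inequality}\label{sec:almost}
Here we combine the last two sections to obtain a weighted form of \eqref{eq:main}, with a negligible error.

\begin{proposition}\label{prop:almost}
Let $v_1,\dots,v_l$ be smooth positive functions with $\lambda_{v_j}\leq2$. Set $w:=\sum v_j^2$, and suppose that
$$
\Lambda:=\frac1w\Big(\sum_j\big(\lambda_{v_j}^2v_j^2-c_m|\nabla v_j|^2\big)+c_m|\nabla\sqrt w|^2\Big)\geq0.
$$
Then
$$
\int wH+\frac7m\int\frac{|\nabla w|^2}w\geq\int w\Big(m\min\big\{\sqrt\Lambda,2\Lambda\big\}-\epsilon\Big).
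$$
\end{proposition}

For instance, if $\sigma(\Gamma)=1$, then $l=1$ and $v_1=1$ give $\int H\geq m-\epsilon$, whereas \eqref{eq:main} asserts that $\int H\geq m$.

\subsection{The barycenter map}
First we convert a partition into a contraction. From now on $W:=\sqrt m$.

\begin{lemma}\label{lem:bary}
For every coarse partition there is a smooth map $q\colon\Gamma\to M$ such that $P:=WX_q$ satisfies $|P|^2\leq W$ and
$$
W\big(m-\|dq\|_1\big)\geq\frac m2\big(\D+|P|^2\big)-3|P^\top|^2.
$$
\end{lemma}

\begin{proof}
In this proof $\E$ denotes the average over $i$ with weights $u_i^2/w$, at a given point $x\in\Gamma$, and we drop the index $i$. Let $\psi:=\nabla\log(u^2/w)$. Then $\E\psi=0$ and
\begin{equation}\label{eq:Dpsi}
\D=\E\beta^2-\frac{\E|\psi|^2}{m(m-2)}.
\end{equation}
Coarseness gives $\E\omega\leq W/9$. So $W_0:=W-\E\omega\geq8\,\E\omega$. Let $q(x)$ be the minimum point of the function $\E(\omega(x)\rho_p)+W_0(x)\rho_x$ on $M$. The Hessian $\mathcal B$ of this function is at least $WI$. Thus $q$ is well defined and smooth, and
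\begin{equation}\label{eq:bary}
\E(\omega\log_qp)+W_0\log_qx=0.
\end{equation}

In $T_qM$, set $V':=\omega(\log_qx-\log_qp)$ and $P':=W\log_qx$. Then $|V'|\leq|V|$, $|P'|=|P|$, and $\E V'=P'$. So, with $\Sigma:=\E|V|^2$,
$$
|P|^2\leq\Sigma\leq2\,\E\omega\leq W_0/4,\qquad\E|V'-P'|^2\leq\Sigma-|P|^2.
$$
Integrating $\ol\nabla^2\rho_p\geq I$ along the geodesic from $q$ to $x$ shows that $\langle V,P\rangle\geq\langle V',P'\rangle$. Hence $U:=\E V$ satisfies $\langle U,P\rangle\geq|P|^2$. It follows that
$$
|U-P|^2\leq|U|^2-|P|^2=:\Delta,\qquad\E|V-U|^2=\Sigma-|P|^2-\Delta.
$$

Now differentiate \eqref{eq:bary} along $\Gamma$. The logarithmic gradient of $\omega u^2/w$ is $\psi-V^\top$. So, with $L:=d(\log_q)_x|_{T_x\Gamma}$ and $v\otimes v':=\langle v',\cdot\rangle v$,
$$
\mathcal B\,dq=W_0L-\E\big(V'\otimes(\psi-V^\top)\big)=L_1-L_2,
$$
where
$$
L_1:=W_0L+P'\otimes U^\top,\qquad L_2:=\E\Big((V'-P')\otimes\big(\psi-(V-U)^\top\big)\Big).
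$$
Thus $W\|dq\|_1\leq\|L_1\|_1+\|L_2\|_1$. By Young's inequality,
\begin{align*}
\|L_2\|_1&\leq\frac{m-1}2\E|V'-P'|^2+\frac{\E|\psi|^2}{2(m-2)}+\frac12\E|V-U|^2\\
&\leq\frac m2\big(\Sigma-|P|^2\big)+\frac{\E|\psi|^2}{2(m-2)}-\frac\Delta2.
\end{align*}
Next, $|L|^2\leq m$, and $\langle Lv,P'\rangle=\langle v,P\rangle$ by Gauss' lemma. Since $|U^\top|\leq|P^\top|+\sqrt\Delta$,
\begin{align*}
\|L_1\|_1\leq\sqrt m\,|L_1|\leq\frac{mW_0}2+\frac{|L_1|^2}{2W_0}
&\leq mW_0+\langle P^\top,U^\top\rangle+\frac18|U^\top|^2\\
&\leq mW_0+3|P^\top|^2+\frac\Delta2.
\end{align*}
By \eqref{eq:bubble}, $W-W_0=\frac12(\Sigma+\E\beta^2)$. Adding the last two estimates and using \eqref{eq:Dpsi} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:almost}]
Apply Proposition~\ref{prop:partition} to each $v_j$, and let $\D_j$ be the resulting excess. The union of these partitions is a coarse partition of $w$, with
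$$
w\D=w\Lambda+\sum v_j^2\big(\D_j-\lambda_{v_j}^2\big).
$$
In particular $\D\geq-4$. Note also that $\Lambda\leq4$, and $\sum|\nabla v_j|^2\leq\poly w+|\nabla\sqrt w|^2$ because $\Lambda\geq0$. Let $q$ be given by Lemma~\ref{lem:bary}. Then $\|dq\|_1\leq2m$. Let $G$ and $Z$ be as in Proposition~\ref{prop:div}, with $G_0=1/4$. Multiplying \eqref{eq:div} by $w$ and integrating gives
$$
\int wH-\int\langle\nabla w,Z\rangle\geq\int\frac wG\Big(\frac m2\big(\D+|P|^2\big)-3|P^\top|^2-\frac23W|Z|^2+We_q\Big).
$$
The function $g:=1/(4G)$ is admissible in Proposition~\ref{prop:partition}, since $1/4\leq G\leq m^{1/4}$. By \eqref{eq:gradG}, $|\nabla g|\leq\poly+H+We_q/G$. So we may replace $\D$ by $\Lambda$ above, and discard the term $We_q$, at the cost of an error
$$
\epsilon\int\Big(w+wH+\frac{|\nabla w|^2}w\Big).
$$
Where $G>1/4$ we have $|P|^2=G^2(1+|Z|^2/3)$, and the remaining integrand is at least $w$ times
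$$
m\sqrt\Lambda+\Big(\Big(\frac m6-3\Big)G-\frac{2W}{3G}\Big)|Z|^2\geq m\sqrt\Lambda+\frac m{25}|Z|^2.
$$
This is where the surplus due to convexity absorbs the error $W$. Where $G=1/4$, the integrand is at least $w$ times
$$
2m\Lambda+\Big(\frac m8-\frac34-\frac{8W}3\Big)|Z|^2\geq2m\Lambda+\frac m{25}|Z|^2.
$$
Since $|\langle\nabla w,Z\rangle|\leq\frac m{25}w|Z|^2+\frac{25}{4m}|\nabla w|^2/w$, the proposition follows after division by $1+\epsilon$.
\end{proof}

\subsection{Two consequences}
The first consequence is a Poincar\'e inequality with the constant of the round sphere.

\begin{lemma}\label{lem:poincare}
Suppose that $\sigma(\Gamma)=1$ and $\int H\leq m$. If $\phi$ is Lipschitz, $|\phi|\leq1$, $|\nabla\phi|\leq1$, and $\int\phi=0$, then
$$
m\int\phi^2\leq\int|\nabla\phi|^2+\epsilon.
$$
\end{lemma}

\begin{proof}
By approximation we may assume that $\phi$ is smooth. For small $t>0$ let $v_\pm^2:=(1\pm t\phi)/2$. Then $w=1$, $\Lambda=1+O(t^2)$, and
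\begin{align*}
\int\Lambda&=\frac12\sum_\pm\Big(\int(1\pm t\phi)^a\Big)^{1/a}-c_m\sum_\pm\int|\nabla v_\pm|^2\\
&=1+\frac{t^2}{m(m-2)}\int\big(m\phi^2-|\nabla\phi|^2\big)+O(t^3),
\end{align*}
with absolute implied constants. By Proposition~\ref{prop:almost}, $\int\sqrt\Lambda\leq1+\epsilon$. Now take $t:=\epsilon^{1/3}$.
\end{proof}

The second consequence concerns sets of small area. Its error is proportional to that area, which will be essential in Section~\ref{sec:proof}.

\begin{lemma}\label{lem:small}
Suppose that $0\leq w\leq1$, $\sqrt w$ is Lipschitz, and $\sigma_0:=\sigma(w>0)\leq m^{-10}$. Then
$$
\int wH+\frac{28}m\int|\nabla\sqrt w|^2\geq(m+\log m)\int w-\frac{\sigma_0}m.
$$
\end{lemma}

\begin{proof}
We may assume that $\int w>m^{-3}\sigma_0$, for otherwise the right hand side is nonpositive. Let $R^m:=\int w^a$. After we divide all lengths in $M$ by $R$, the function $v:=\sqrt w$ has $\|v\|=1$, and $\Lambda=\lambda_v^2=w^{a-1}\leq1$. Apply Proposition~\ref{prop:almost} to smooth positive approximations of $v$, and note that $\min\{\sqrt\Lambda,2\Lambda\}\geq\Lambda$. In the original metric this gives
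$$
\int wH+\frac{28R}m\int|\nabla\sqrt w|^2\geq\frac1R\Big(m\int w^a-\epsilon\int w\Big).
$$
By Jensen's inequality $\int w^a\geq m^{-6/(m-2)}\int w$. So the expression in parentheses is at least $(m-8\log m)\int w$. Finally $R^m\leq\sigma_0$, and therefore $1/R\geq1+10\log m/m$.
\end{proof}

\section{Hypersurfaces with Small Total Mean Curvature}\label{sec:near}
Throughout this section we assume that
\begin{equation}\label{eq:assume}
\sigma(\Gamma)=1,\qquad\int H\leq m.
\end{equation}
Let $p$ minimize $\int\varrho(\dist(p,\cdot))$, where $\varrho'(r)=\min\{r,2\}$. Set $r:=\dist(p,\cdot)$ and $\Pi:=\log_p/r$. Then
\begin{equation}\label{eq:center}
\int\min\{r,2\}\,\Pi=0.
\end{equation}
So $p$ is an interior point of $\Omega$, for otherwise $\log_p(\Gamma)$ would lie in a half-space bounded by a hyperplane through the origin, without lying in that hyperplane. Thus $\Pi$ is a diffeomorphism from $\Gamma$ to the unit sphere of $T_pM$. Pull back the round metric by $\Pi$, and let $|\cdot|_\circ$, $\nabla^\circ$, and $\gamma$ be the resulting norm, gradient, and probability measure on $\Gamma$. Let $\theta$ be as in Lemma~\ref{lem:fixed}, and set
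$$
\eta:=m\log r,\qquad\kappa:=|\det(r\,d\Pi)|.
$$
The singular values of $r\,d\Pi$ are at most $1$, and hence at least $\kappa$. So, for $v\in T\Gamma$,
\begin{equation}\label{eq:compare}
r|v|_\circ\leq|v|\leq\frac r\kappa|v|_\circ,\qquad e^\eta\gamma=\kappa\sigma,\qquad|\nabla\eta|=\frac{m\sin\theta}r.
\end{equation}

Put $\alpha:=1/10$, let $f$ be the truncation of $\eta$ to $[-\alpha,\alpha]$, and let $S:=\{|\eta|\leq1\}\subset\Gamma$. We measure the deviation of $\Gamma$ from a Euclidean sphere by
\begin{gather*}
F:=\int f^2\,d\gamma,\qquad\HH:=\int_SH\sin^2\theta,\\
\N:=\int_S\big(e_p+m\sin^2\theta\big)+\int(1-\kappa)+\sigma(\eta>\alpha).
\end{gather*}
Fix an integer $K\geq2$, which will be chosen in Section~\ref{sec:proof} as an absolute constant. From now on $\poly$, $\epsilon$, and the lower bound on $m$ may depend on $K$, but $C$ and $c$ do not.

\begin{proposition}\label{prop:spectral}
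If \eqref{eq:assume} holds, then
$$
F\leq\Big(\frac12+\epsilon\Big)\HH+\frac{C\N}{\sqrt K},\qquad\gamma(\eta<-\alpha)\leq\frac{C\N}{\sqrt K}.
$$
\end{proposition}

Unlike the estimates of Section~\ref{sec:almost}, these have no additive error. To prove them we first show that $\Gamma$ is close to a Euclidean sphere (Section~\ref{subsec:close}). We then write $f=\sum f_k$, where $f_k$ is a spherical harmonic of degree $k$, and bound $F_k:=\int f_k^2\,d\gamma$ separately for $k>K$, $k\leq1$, and $2\leq k\leq K$.

\subsection{Closeness to the sphere}\label{subsec:close}

\begin{lemma}\label{lem:close}
The quantities $\int\min\{\eta^2,1\}$, $\N$, $\HH$, $F$, and the total variation of $\sigma-\gamma$ are negligible.
\end{lemma}

\begin{proof}
We argue as in the equality case of \cite{openai}. Let $\ol r:=\min\{r,2\}$. The map $\ol r\,\Pi$ is $1$-Lipschitz. By \eqref{eq:center}, Lemma~\ref{lem:poincare} applies to the components of $\ol r\,\Pi/2$, and gives $m\int\ol r^2\leq\int|d(\ol r\,\Pi)|^2+\epsilon$. Adding twice the integral of the inequality in Lemma~\ref{lem:fixed}, we obtain
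$$
m\int\Big(\ol r^2+\frac2r-3\Big)+\int\big(m-|d(\ol r\,\Pi)|^2\big)+\int\frac2r\Big(e_p+\frac m{40}\sin^2\theta\Big)+\frac34\HH\leq\epsilon.
$$
All these integrands are nonnegative, and $\ol r^2+2/r-3\geq\min\{(r-1)^2,1\}$. Where $r<2$,
$$
1-\kappa\leq m-|r\,d\Pi|^2=m-|d(\ol r\,\Pi)|^2+\sin^2\theta.
$$
So the first three quantities are negligible. Since $\sigma$ and $\gamma$ are probability measures, the total variation of $\sigma-\gamma$ is $2\int(1-\kappa e^{-\eta})_+$, which is therefore negligible. Hence so is $F$.
\end{proof}

Next we show that most chords of $\Gamma$ behave like those of the sphere. For $y\in\Gamma$ set $\rho_y^\circ:=1-\langle\Pi(\cdot),\Pi(y)\rangle$.

\begin{lemma}\label{lem:pairs}
For all $(x,y)$ outside a set of negligible $\gamma\times\gamma$-measure,
$$
|\rho_y(x)-\rho_y^\circ(x)|\leq\epsilon,\qquad|\nabla\rho_y(x)-\nabla^\circ\rho_y^\circ(x)|\leq\epsilon.
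$$
\end{lemma}

\begin{proof}
Let $x\colon[0,\pi]\to\Gamma$ be a unit speed geodesic of the round metric, with uniformly distributed initial point $y:=x(0)$ and direction. By \eqref{eq:compare} and Lemma~\ref{lem:close}, the expectation of
$$
\int_0^\pi1_S(x)\Big(|(\eta\circ x)'|+\Big(\frac{|x'|}r-1\Big)+|x'|\sin\theta\Big)dt
$$
is at most $C\int_S(m\sin\theta+1-\kappa)\leq\epsilon$. So, outside an event of negligible probability, both this integral and $\eta(y)$ are negligible. By continuity the curve then stays in $S$, with $|r-1|\leq\epsilon$ along it, and $\int_0^\pi\big||x'|-1\big|\,dt\leq\epsilon$. Fix such a curve.

Since $\log_{x(t)}$ is $1$-Lipschitz, $|X_p-X_y|\leq r(y)$ at $x(t)$. Thus $\langle X_y,X_p\rangle\geq\rho_y-\epsilon$, and so $\langle X_y,\nu\rangle\geq\rho_y-\epsilon-C\sin\theta$. With $\psi(t):=1-\rho_y(x(t))$, it follows that
\begin{equation}\label{eq:chord}
|\nabla\rho_y|^2=2\rho_y-\langle X_y,\nu\rangle^2\leq1-\psi^2+\zeta,\qquad\zeta:=\epsilon+C\sin\theta.
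\end{equation}
Furthermore $\psi(0)=1$ and $|\psi|\leq1+\epsilon$. Since $\log_p$ is $1$-Lipschitz, $\psi(\pi)\leq-1+\epsilon$. Also $\int_0^\pi\zeta|x'|\,dt\leq\epsilon$. Let $\epsilon_1$ be the square root of the largest of these negligible bounds, and set $\vartheta:=\arccos(\psi/(1+\epsilon_1))$. By \eqref{eq:chord},
$$
\vartheta'\leq|x'|(1+\zeta/\epsilon_1).
$$
So $\int_0^\pi(\vartheta'-1)_+\,dt\leq\epsilon$. But $\vartheta(0)\leq\epsilon$ and $\vartheta(\pi)\geq\pi-\epsilon$. Hence $\int_0^\pi|\vartheta'-1|\,dt\leq\epsilon$.

Consequently $|\psi(t)-\cos t|\leq\epsilon$ for all $t$. Furthermore, for $t$ outside a set of negligible length,
$$
\langle\nabla\rho_y,x'\rangle\geq\sin t-\epsilon,\qquad|\nabla\rho_y|\leq\sin t+\epsilon,\qquad|x'|\leq1+\epsilon,
$$
and therefore $|\nabla\rho_y-(\sin t)x'|\leq\epsilon$. These are the desired estimates at $(x(t),y)$, where $\rho_y^\circ=1-\cos t$ and $\nabla^\circ\rho^\circ_y=(\sin t)x'$. It remains to note that $(x(t),y)$ has distribution $\gamma\times\gamma$ when $t$ has density proportional to $\sin^{m-1}t$, and this density is at most $\poly$.
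\end{proof}

\subsection{High degrees, and degrees zero and one}

\begin{lemma}\label{lem:high}
$\sum_{k>K}F_k\leq C\N/\sqrt K$.
\end{lemma}

\begin{proof}
Let $P_s$ be the heat semigroup of the round sphere, and $\mu_k:=k(k+m-1)$ be the eigenvalues of its Laplacian. Set
$$
t:=\frac1{Km},\qquad B:=\int_0^t\nabla^\circ P_sf\,ds,\qquad Q:=\int df(B)\,d\gamma=\sum\big(1-e^{-t\mu_k}\big)F_k.
$$
Then $\sum_{k>K}F_k\leq2Q$, and $\int|B|_\circ^2\,d\gamma=\sum_{k\geq1}(1-e^{-t\mu_k})^2F_k/\mu_k\leq tQ$. Since the sphere has nonnegative Ricci curvature, $|\nabla^\circ P_sf|_\circ^2\leq\sup f^2/(2s)$ \cite[Sec.~4.7]{bgl}. So $|B|_\circ^2\leq t$. As $\sigma=e^\eta\gamma+(1-\kappa)\sigma$, it follows that $\int_S|B|_\circ^2\leq Ct(Q+\N)$. By \eqref{eq:compare} and the Cauchy-Schwarz inequality,
$$
Q\leq Cm\int_S|B|_\circ\sin\theta\leq C\sqrt{\N(Q+\N)/K}.
$$
Thus $Q\leq C\N/\sqrt K$.
\end{proof}

\begin{lemma}\label{lem:zero}
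$F_0+F_1\leq\epsilon(F+\N)$.
\end{lemma}

\begin{proof}
Let either $\phi=\varrho=1$, or $\phi$ be a component of $\Pi$ and $\varrho=\min\{r,2\}$. By \eqref{eq:assume} and \eqref{eq:center}, $\int\varrho\phi\,d\sigma=\int\phi\,d\gamma$. The set $\{|\eta|>\alpha\}$ has measure at most $C(F+\N)$ with respect to both $\sigma$ and $\gamma$. On its complement, write $\sigma=e^\eta\gamma+(1-\kappa)\sigma$. There $\varrho e^\eta-1=jf+O(f^2)$, with $j=1$ or $j=1+1/m$. It follows that $|\int f\phi\,d\gamma|\leq C(F+\N)$. So $F_0+F_1\leq\poly(F+\N)^2$, and Lemma~\ref{lem:close} completes the proof.
\end{proof}

\subsection{Intermediate degrees}
The remaining harmonics will be controlled by $\HH$. Since $M$ has no lower curvature bound, we cannot control the covariant derivatives of $\nabla^\circ f_k$. So we replace these fields by combinations of the fields $\nabla\rho_y$, whose derivatives are given by \eqref{eq:first}. Set
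$$
Y:=\nabla\rho_p,\qquad S':=\{|\eta|\leq1/2\},\qquad\mathfrak m:=1+H+\int_Se_y\,d\gamma(y).
$$
Note that $|Y|=r\sin\theta$. Fix a smooth function $\chi\colon\R\to[0,1]$ which equals $1$ on $[-\frac14,\frac14]$ and is supported in $[-\frac12,\frac12]$.

\begin{lemma}\label{lem:m}
$\int_{S'}\mathfrak m\leq\poly$, and $\int_{S'}|Y|^2\mathfrak m\leq\poly(\N+\HH)^{2/3}$.
\end{lemma}

\begin{proof}
For $y\in S$, and Lipschitz $\zeta\geq0$ supported in $S$, \eqref{eq:first} gives
$$
\int\zeta e_y\leq3\int\big(\zeta H+|\nabla\zeta|\big).
$$
Taking $\zeta=\chi(\eta/2)$ proves the first claim. Next take $\zeta=\chi(\eta/2)(|Y|-t)_+^2$, where $0<t\leq1$. By \eqref{eq:first}, $|\nabla|Y||\leq1+e_p+2H$ on $S$. So
$$
\zeta H+|\nabla\zeta|\leq C\,1_{|Y|>t}\,|Y|(m+e_p+H)\leq C\Big(e_p+\frac{m+H}t\sin^2\theta\Big)
$$
on $S$. Since $|Y|^2\leq2t^2+2\zeta$ on $S'$, we obtain $\int_{S'}|Y|^2\mathfrak m\leq\poly(t^2+(\N+\HH)/t)$. Now let $t\to(\N+\HH)^{1/3}$.
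\end{proof}

\begin{lemma}\label{lem:middle}
$2\sum_{k=2}^KF_k\leq\HH+\epsilon(\HH+\N)$.
\end{lemma}

\begin{proof}
Set $h:=f_2+\dots+f_K$ and $D:=\frac1m\int|\nabla^\circ h|_\circ^2\,d\gamma$. Then $2\sum_{k=2}^KF_k\leq D\leq\epsilon$. The orthogonal projection onto the harmonics of degrees $2,\dots,K$ has kernel $\Psi(\rho_y^\circ(x))$, where $\Psi$ is a polynomial of degree $K$. On $[0,2]$, $|\Psi|$ is bounded by the rank of this projection. So the coefficients of $\Psi$ are bounded by $\poly$, and $|h|+|\nabla^\circ h|_\circ\leq\poly\sqrt D$. Define vector fields
$$
b:=\frac{\chi(\eta)}m\int_S\Psi'(\rho_y)\,\nabla\rho_y\,h(y)\,d\gamma(y),\qquad
b_0:=1_{|\eta|<\alpha}\,\frac{\kappa e^{-\eta}}{mr^2}\nabla^\circ h.
$$
Both vanish outside $S'$. By \eqref{eq:first} and \eqref{eq:compare},
\begin{equation}\label{eq:b}
|b|+|b_0|\leq\poly\sqrt D,\qquad|\nabla b|\leq\poly\sqrt D\,\mathfrak m.
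\end{equation}
By Lemmas~\ref{lem:close} and \ref{lem:pairs}, outside a set of negligible measure, $r$ and $\kappa$ are within $\epsilon$ of $1$, and both $b$ and $b_0$ are within $\epsilon\sqrt D$ of $\nabla^\circ h/m$. Thus
\begin{equation}\label{eq:b2}
\int|b-b_0|^2\leq\epsilon D,\qquad m\int r^3|b|^2\leq(1+\epsilon)D.
\end{equation}
Since $mY=r^2\nabla\eta$, we have $m\int\langle Y,b_0\rangle=\frac1m\int df(\nabla^\circ h)\,d\gamma=D$. Therefore
\begin{equation}\label{eq:Yb}
m\int\langle Y,b\rangle\geq D-\epsilon(D+\N).
\end{equation}

Put $s:=\langle X_p,\nu\rangle\in(0,r]$, so that $\Div Y=m+e_p-Hs$. As $Y$ is a gradient,
$$
\Div\Big(\langle Y,b\rangle Y-\tfrac12|Y|^2b\Big)=\langle Y,b\rangle\Div Y+\langle\nabla_Yb,Y\rangle-\tfrac12|Y|^2\Div b.
$$
By \eqref{eq:b} and Lemma~\ref{lem:m}, the integrals of the last two terms are bounded in absolute value by
$$
\poly\sqrt D\,(\N+\HH)^{2/3}\leq\poly(\N+\HH)^{1/6}(D+\N+\HH)\leq\epsilon(D+\N+\HH).
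$$
Also $\int e_p|\langle Y,b\rangle|\leq\poly\sqrt D\,\N\leq\epsilon\N$. So \eqref{eq:Yb} gives
\begin{equation}\label{eq:cross}
\int Hs\langle Y,b\rangle\geq D-\epsilon(D+\N+\HH).
\end{equation}
Next, by Lemma~\ref{lem:m}, $\int_{S'}|Y|\mathfrak m\leq\epsilon$. So \eqref{eq:b} and \eqref{eq:b2} yield
\begin{equation}\label{eq:square}
\int Hsr^3|b|^2=\int(m+e_p)r^3|b|^2+\int\big\langle Y,\nabla(r^3|b|^2)\big\rangle\leq(1+\epsilon)D.
\end{equation}
Finally, $2s\langle Y,b\rangle\leq\sin^2\theta+sr^3|b|^2$. Multiplying by $H$, integrating over $S$, and using \eqref{eq:cross} and \eqref{eq:square}, we obtain $\HH\geq D-\epsilon(D+\N+\HH)$, as desired.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spectral}]
The bound for $F$ follows from Lemmas~\ref{lem:high}, \ref{lem:zero}, and \ref{lem:middle}. Furthermore $|f_0+\dots+f_K|\leq\poly\sqrt F\leq\alpha/2$. So $|\sum_{k>K}f_k|\geq\alpha/2$ on $\{\eta<-\alpha\}$, and the second bound follows from Lemma~\ref{lem:high}.
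\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
After rescaling $M$ we may assume that $\sigma(\Gamma)=1$. Then \eqref{eq:main} states that $\int H\geq m$, and equality holds for the Euclidean unit ball. So it suffices to show that \eqref{eq:assume} forces $\Omega$ to be isometric to that ball. Assume \eqref{eq:assume}, and keep the notation of Section~\ref{sec:near}.

\subsection{Vanishing of the deviation}
We estimate $H$ by Lemma~\ref{lem:small} where $\eta$ is large, and by Lemma~\ref{lem:fixed} elsewhere. To this end let $t:=10^{-3}$, and
$$
w:=\big(1-e^{-t(\eta-\alpha/2)_+}\big)^2.
$$
Then $|\nabla\sqrt w|\leq t(1-w)|\nabla\eta|$, and $r\geq1$ where $w>0$. So the field $Z$ of Lemma~\ref{lem:fixed} satisfies
$$
|\langle\nabla w,Z\rangle|+\frac{28}m|\nabla\sqrt w|^2\leq(1-w)\frac{m\sin^2\theta}{80\,r}.
$$
By Lemma~\ref{lem:close}, $\sigma_0:=\sigma(\eta>\alpha/2)$ is negligible, so Lemma~\ref{lem:small} applies to $w$. Add to it the inequality of Lemma~\ref{lem:fixed}, integrated against $1-w$. Since $\int H\leq m$, and $w\leq t^2$ on $S$, we obtain
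$$
0\geq\int\Big((1-w)\Big(\frac mr-m\Big)+w\log m\Big)+\frac1{100}\int_S\big(e_p+m\sin^2\theta\big)+\frac\HH3-\frac{\sigma_0}m.
$$
Note that $m/r-m\geq-\eta$. So the first integrand is at least $-\eta$ on $\{\eta\leq\alpha\}$. On $\{\eta>\alpha\}$ it is at least $1$, because there $(1-w)\eta\leq C$ and $w\geq c$.

By \eqref{eq:compare}, $\gamma\leq\sigma$ on $\{\eta>\alpha\}$. Hence $\sigma(\eta\leq\alpha)\leq\gamma(\eta\leq\alpha)$. With $\varphi(\eta):=(\eta-1)e^\eta+1$, it follows that
\begin{align*}
\int_{\eta\leq\alpha}\eta&\leq\int_{\eta\leq\alpha}(\eta-1)+\gamma(\eta\leq\alpha)\\
&=\int_{\eta\leq\alpha}\varphi(\eta)\,d\gamma-\int_{\eta\leq\alpha}(1-\eta)(1-\kappa).
\end{align*}
Now $\varphi(\eta)\leq e^\alpha\eta^2/2\leq0.56\,\eta^2$ for $|\eta|\leq\alpha$, and $\varphi(\eta)\leq1$ for $\eta\leq0$. Also $\sigma_0\leq\N+CF$. Combining these estimates gives
$$
\frac\N{100}+\frac\HH3\leq\frac35F+\gamma(\eta<-\alpha)+\frac\N m.
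$$
By Proposition~\ref{prop:spectral}, the right hand side is at most
$$
\Big(\frac3{10}+\epsilon\Big)\HH+\Big(\frac C{\sqrt K}+\frac1m\Big)\N.
$$
Choose $K$ so that $C/\sqrt K\leq1/200$. Then, for sufficiently large $m$, we conclude that $\N=\HH=0$. Hence $F=0$ as well.

\subsection{Flatness}
Since $F=0$ and $\N=0$, we have $r\equiv1$ and $\kappa\equiv1$ on $\Gamma$. So $\Omega$ is the unit ball centered at $p$, and $\Pi$ is an isometry by \eqref{eq:compare}. Thus any normal Jacobi field $J$ along a unit speed geodesic from $p$, with $J(0)=0$ and $|J'(0)|=1$, satisfies $|J(1)|=1$. Since the curvature is nonpositive, $|J|$ is convex, and so $|J(s)|=s$ for $0\leq s\leq1$. Hence $\exp_p$ maps the unit ball of $T_pM$ isometrically onto $\Omega$. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Generalizations and consequences}
We continue to assume that $n\geq n_0$.

\subsubsection{Nonsmooth hypersurfaces}
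For any convex hypersurface $\Gamma$, the outer parallel hypersurfaces $\Gamma^t$, $t>0$, are $C^{1,1}$. Total mean curvature is monotone under nesting of $C^{1,1}$ convex hypersurfaces \cite{gs-total}. So one may define $\M(\Gamma):=\lim_{t\to0}\M(\Gamma^t)$. Smoothing the distance function of $\Omega$ by the method of Greene and Wu, as in \cite[Sec.~3.4]{ghrs}, gives a smooth convex hypersurface $\Gamma'$ between $\Gamma$ and $\Gamma^t$. Then $\M(\Gamma^t)\geq\M(\Gamma')$. Also $|\Gamma'|\geq|\Gamma|$, since projection onto $\Omega$ is $1$-Lipschitz. Thus \eqref{eq:main} holds for all convex hypersurfaces.

\subsubsection{Area growth and volume}
For smooth convex $\Gamma$ we have $\frac d{dt}|\Gamma^t|=\M(\Gamma^t)$. So Theorem~\ref{thm:main} yields the Brunn-Minkowski type inequality
$$
|\Gamma^t|^{\frac1{n-1}}\geq|\Gamma|^{\frac1{n-1}}+t\,|\S^{n-1}|^{\frac1{n-1}}.
$$
Furthermore, by \cite[Thm.~1.1]{openai}, $|\Gamma|$ is at least the area of the Euclidean sphere which encloses the volume $|\Omega|$. Together with \eqref{eq:main} this gives
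$$
\M(\Gamma)\geq n(n-1)\,|\mathbf B^n|^{\frac2n}\,|\Omega|^{\frac{n-2}n},
$$
where $\mathbf B^n$ is the unit ball in $\R^n$. So Euclidean balls also minimize total mean curvature among convex bodies of given volume.

\end{document}
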